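\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{rk}[defn]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\newcommand{\Cn}{\mathcal{C}_n}
\newcommand{\Id}{\mathrm{I}}

\title{Bi-Lipschitz smoothing of cones and limit spaces by the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much the Ricci flow distorts a noncollapsed space with a lower curvature bound while smoothing it out. In a gauge modelled on expanding solitons, the distortion is bounded in terms of the dimension and the volume alone. This holds under a lower bound on the sectional curvature in dimension three, and on the PIC1 curvature (for instance on the curvature operator) in higher dimensions. As a consequence, noncollapsed limits of such manifolds are Lipschitz manifolds, and the bi-Lipschitz form of Perelman's stability theorem holds for them.
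\end{abstract}
\maketitle

\section{Introduction}

Given a metric space which is smoothed out by a Ricci flow, we ask how much of its metric structure survives the smoothing. The model case is the cone $(C(X),dr^2+r^2g_X)$ over a closed simply connected manifold with $\Rm(g_X)\geq 1$. Deruelle \cite{Der} proved that it is the asymptotic cone of a unique expanding gradient Ricci soliton with nonnegative curvature operator. Here an expanding gradient Ricci soliton, or expander, is a complete manifold $(M^n,g)$ with a function $f$ such that
\begin{equation}\label{eq-exp}
\Ric(g)+\frac{g}{2}=\nabla^2f.
\end{equation}
It generates a self-similar Ricci flow $(g(t))_{t>0}$ coming out of the cone. This flow does not preserve lengths up to a bounded factor: at the critical point of $f$, a unit eigenvector of $\Ric(g)$ with eigenvalue $\lambda$ has length $t^{-\lambda}$ at time $t$. The identity map from the cone to a positive time slice is therefore only bi-H\"older.

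The same loss occurs in the general theory. Noncollapsed limits of manifolds with a suitable lower curvature bound are smoothed out by the Ricci flow, and one deduces that they are locally bi-H\"older to smooth manifolds, with an exponent depending on the volume \cite{ST21,BCW,Lai,MT}. The purpose of this article is to show that this loss is an effect of the gauge. We first fix the curvature condition.

\begin{defn}
For $n\geq4$, let $\Cn$ be the cone of weakly PIC1 curvature tensors, that is, those satisfying
$$K_{13}+K_{23}+\lambda^2(K_{14}+K_{24})-2\lambda\Rm_{1234}\geq0$$
for every orthonormal four-frame and every $\lambda\in[0,1]$, where $K_{ij}$ is the sectional curvature of $e_i\wedge e_j$. Let $\mathcal{C}_3$ be the cone of nonnegative sectional curvature. Denote by $\Id$ the curvature tensor of the unit sphere.

For $n\geq 3$ and $v>0$, the class $\mathfrak{M}(n,v)$ consists of the complete connected manifolds $(M^n,g)$ such that
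$$\Rm(g)+\Id\in\Cn,\qquad \vol B(x,1)\geq v\quad\forall x\in M.$$
\end{defn}

The cone $\Cn$ contains the nonnegative curvature operators and the tensors with nonnegative complex sectional curvature. No upper bound on the curvature is assumed. Our first main theorem says that, up to a uniform bi-Lipschitz change of metric, one comes for free.

\begin{theo}\label{theo-I}
There are constants $L$ and $(L_k)_{k\geq0}$, depending only on $n$ and $v$, such that every $(M^n,g)\in\mathfrak{M}(n,v)$ carries a smooth metric $\bar g$ with
$$L^{-2}g\leq\bar g\leq L^2g,\qquad \inj(\bar g)\geq L^{-1},\qquad|\nabla^k\Rm(\bar g)|\leq L_k\quad\forall k\geq0.$$
\end{theo}

The second aim of the paper is to describe the limit spaces. Perelman's stability theorem \cite{Per} provides homeomorphisms between noncollapsed Alexandrov spaces that are close in the Gromov-Hausdorff sense. Perelman claimed that they can be chosen bi-Lipschitz, see \cite{Kap}, but we know of no written proof. Bi-Lipschitz charts near almost Euclidean points go back to \cite{BGP}, and the case of surfaces is understood \cite{BL,BB}. The next theorem requires no closeness to Euclidean space.

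\begin{theo}\label{theo-II}
There is $L=L(n,v)$ with the following property. Let $(M_i^n,g_i,p_i)$ be complete manifolds with $\Rm(g_i)+\Id\in\Cn$ and $\vol B(p_i,1)\geq v$, converging to $(X,d,p)$ in the pointed Gromov-Hausdorff topology.
\begin{enumerate}
\item The ball $B(p,1/L)$ has an $L$-bi-Lipschitz embedding in $\mathbb{R}^n$ whose image contains a neighborhood of the image of $p$. Every point of $X$ has a neighborhood which is bi-Lipschitz homeomorphic to a Euclidean ball.
\item If $(M_i,g_i)\in\mathfrak{M}(n,v)$ for all $i$, then $X$ is $L$-bi-Lipschitz homeomorphic to a complete smooth manifold of bounded geometry.
\item If moreover $X$ is compact and $\theta_i:M_i\to X$ are the approximation maps realizing the convergence, then for $i$ large there are $L$-bi-Lipschitz homeomorphisms $H_i:M_i\to X$, and $\sup_{M_i}d(H_i,\theta_i)\to0$.
\end{enumerate}
\end{theo}

In other words, Lipschitz stability holds for all noncollapsing sequences of closed Riemannian three-manifolds with sectional curvature bounded below. It also holds in every higher dimension under a lower bound on the curvature operator.

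The constants are invariant under blow-down, which gives a global statement. The underlying manifold below was known to be diffeomorphic to $\mathbb{R}^n$ \cite{HL}.

\begin{theo}\label{theo-III}
Let $(M^n,g)$ be complete, with $\Rm(g)\in\Cn$ and $\vol B(p,r)\geq vr^n$ for some $p\in M$ and all $r>0$. Then $(M,g)$ and each of its asymptotic cones are $L(n,v)$-bi-Lipschitz homeomorphic to the Euclidean space $\mathbb{R}^n$.
\end{theo}

\begin{coro}\label{coro-cones}
Let $(X^{n-1},g_X)$, $n\geq3$, be closed and simply connected, with $\Rm(g_X)\geq1$ and $\vol(X)\geq v$. Then the cone $C(X)$ and the expander of \cite{Der} are $L(n,v)$-bi-Lipschitz homeomorphic to $\mathbb{R}^n$. If $n\geq4$, then $X$ is $L(n,v)$-bi-Lipschitz diffeomorphic to the round sphere.
\end{coro}

The volume bound cannot be dropped, as thin cones show. For $n\geq4$, a Ricci lower bound would not suffice: the blow-down of the Eguchi-Hanson metric is not a manifold. Two natural cases are \emph{not} settled here. One is a lower Ricci bound in dimension three, see remark \ref{rk-3d}. The other is a lower sectional curvature bound in dimension $n\geq4$, and more generally Alexandrov spaces which are not limits of the manifolds above.

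Our starting point is the following existence result. It is due to Lai \cite{Lai}, after Simon \cite{Sim}, Hochard \cite{Hoc}, Simon-Topping \cite{ST21} and Bamler, Cabezas-Rivas and Wilking \cite{BCW}.

\begin{theo}[\cite{Lai}]\label{theo-exi}
There are positive constants $\tau$ and $A$, depending only on $n$ and $v$, with the following property. Let $(M^n,g)$ be complete with $\Rm(g)+\Id\in\Cn$. Let $p\in M$ and $s\in(4,\infty]$, and assume that $\vol B(x,1)\geq v$ for all $x\in B(p,s-1)$. Then there is a smooth Ricci flow on $B(p,s-2)\times[0,\tau]$ starting from $g$, complete if $s=\infty$, such that on $B(p,s-3)\times(0,\tau]$,
$$|\Rm(g(t))|\leq\frac At,\qquad\Rm(g(t))+A\,\Id\in\Cn,\qquad\inj(g(t))\geq\sqrt{t/A}.$$
\end{theo}

The last estimate follows from the first two by \cite[Lemma 2.3]{ST22} and \cite{CGT}.

We do not compare $g(0)$ and $g(t)$ through the identity. We use the flow of the vector field
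\begin{equation}\label{def-V}
V:=-t\,(g+2t\Ric)^{-1}\nabla\R,
\end{equation}
where $\R$ is the scalar curvature, and we prove that this flow is uniformly bi-Lipschitz.

Let us say which ideas come from earlier work. The field $V$ is a damped version of the field $-\frac12\Ric^{-1}\nabla\R$ which detects solitons in the equality case of Hamilton's Harnack inequality \cite{Ham}, and which is used in \cite[Section 4]{Der}. The tensor $\nabla^2u-g-2t\Ric$, where $u$ solves the heat equation starting from half a squared distance function, was introduced by Deruelle, Schulze and Simon \cite{DSS}. Chan, Lee and Peachey \cite{CLP} showed that a norm of this tensor is a subsolution of $\partial_t-\Delta-\R$, and deduced that weakly PIC1 flows out of exact cones are expanders, extending \cite{SS}. The use of this operator to propagate integral bounds goes back to \cite{BCW}. The recent uniqueness and stability theorems \cite{FLS,CLL} compare two flows, whereas we compare two time slices of one flow, and we do not use them. To our knowledge, the gauge (\ref{def-V}) and the summability of the above tensor over all scales are new.

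The paper is organized along the steps of the proof.
\begin{enumerate}
\item In section \ref{sec-gauge} we state the distortion estimate, theorem \ref{theo-dist}. The field $V$ is designed so that $\nabla u$ is parallel along its integral curves whenever $u$ is a soliton potential. Differentiating this property bounds the stretching rate of $V$ by the failure of $u$ to be a soliton potential.
\item In section \ref{sec-sum} we attach a function $u$ to an arbitrary point $p$ and show that this failure is summable over all scales: theorem \ref{theo-sum}. At time zero, this amounts to the Bishop-Gromov monotonicity formula. A weighted $L^1$ estimate carries it to positive times. Theorem \ref{theo-dist} then follows by integrating along the curve issued from $p$.
\item Section \ref{sec-app} contains the proofs of the theorems stated above. Standard facts are gathered in the appendix.
\end{enumerate}

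\section{A gauge adapted to expanders}\label{sec-gauge}

\subsection{Setting and main estimate}
Symmetric $2$-tensors are identified with endomorphisms. We write $B_t$, $d_t$ and $d\mu_t$ for the balls, the distance and the measure of $g(t)$. We write $\Ric_2\geq-A$ if $K_{12}+K_{13}\geq-A$ for every orthonormal triple. This implies $\Ric\geq-(n-1)A/2$. Taking $\lambda=0$ in the definition of $\Cn$ shows that $\Rm+A\,\Id\in\Cn$ implies $\Ric_2\geq-2A$.

\begin{defn}\label{def-contr}
Let $n\geq 3$, $A\geq1$ and $T\leq 1$. A smooth Ricci flow $(M^n,g(t))_{t\in[0,T]}$, possibly incomplete, is \emph{$A$-controlled at $p$} if $B_0(p,10)$ is relatively compact and if, on this ball and for $t\in(0,T]$,
\begin{equation}\label{hyp}
|\Rm|\leq\frac At,\qquad\inj\geq\sqrt{t/A},\qquad\Ric_2\geq-A.
\end{equation}
When $n=3$, we also require the sectional curvature of $g(0)$ to be at least $-A$ on this ball.
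\end{defn}

In sections \ref{sec-gauge} and \ref{sec-sum}, the flow is $A$-controlled at $p$ and $T\leq T_0$. The positive constants $c$, $C$, $C_i$ and $T_0$ depend only on $n$ and $A$ unless stated otherwise. Define
$$P:=g+2t\Ric.$$
If $T_0$ is small, then $g/2\leq P\leq Cg$. The field $V=-tP^{-1}\nabla\R$ is thus defined and smooth up to $t=0$. By lemma \ref{lem-std}, on $B_0(p,6)$,
\begin{equation}\label{est-V}
|V|\leq\frac{C}{\sqrt t},\qquad|\nabla V|\leq\frac Ct.
\end{equation}
Let $\Phi_t$ be its flow: $\partial_t\Phi_t=V(\Phi_t,t)$ and $\Phi_0=\mathrm{id}$.

\begin{theo}\label{theo-dist}
There are $T_0$ and $C$, depending only on $n$ and $A$, such that if the flow is $A$-controlled at $p$ and $T\leq T_0$, then $\Phi_t(p)$ is defined for all $t\in[0,T]$ and
$$d_0(p,\Phi_t(p))\leq C\sqrt t,\qquad C^{-1}|w|_{g(0)}\leq|d_p\Phi_t(w)|_{g(t)}\leq C|w|_{g(0)}\quad\forall w\in T_pM.$$
\end{theo}

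The proof is completed in section \ref{sec-end}.

\subsection{Motivations}
Along the integral curves of $V$, lengths change at the rate $\nabla V-\Ric$. Both terms are of order $1/t$, so a cancellation is needed.

Consider the flow of an expander. By (\ref{eq-exp}), a suitable multiple $u$ of the potential satisfies $\nabla^2u=P$, and the identity $\nabla\R=-2\Ric(\nabla f)$ reads $t\nabla\R=-\Ric(\nabla u)$. Hence $V=P^{-1}\Ric(\nabla u)$. At the critical point of $u$, one gets
$$V=0,\qquad\nabla V=P^{-1}\Ric\,P=\Ric.$$
So the stretching vanishes exactly at the point where the identity map degenerates.

For a general flow, we will show that \emph{every} integral curve of $V$ behaves like the critical point of an expander, up to errors which are integrable against $dt/t$. The potential depends on the curve, but $V$ does not.

\subsection{Transport identities}
Extend the Levi-Civita connections to a metric connection $D$ on the bundle $TM$ over $M\times[0,T]$ by setting $D_tw:=\partial_tw-\Ric(w)$. Its curvature $\mathbf{R}$ is $\Rm$ on pairs of spatial directions, and $\mathbf{R}(\partial_t,w)$ is a contraction of $\nabla\Ric$ with $w$. Put
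$$Z:=\partial_t+V,\qquad D_Z=D_t+\nabla_V.$$

\begin{defn}
The \emph{soliton defect} of a solution $u$ of $\partial_tu=\Delta u$ is the tensor $S:=\nabla^2u-P$. We set
$$\varepsilon:=|S|+\sqrt t\,|\nabla S|+t\,|\nabla^2S|.$$
\end{defn}

Both $\nabla^2u$ and $\Ric$ solve the Lichnerowicz heat equation along the Ricci flow \cite[Chap.~2]{CLN}, and therefore so does $P$. Consequently,
\begin{equation}\label{evo-S}
D_tS=\Delta S+2\Rm\ast S,\qquad(\Rm\ast S)_{ij}:=\Rm_{iklj}S_{kl}.
\end{equation}
The sign convention is $\Rm_{ijji}=K_{ij}$.

\begin{prop}\label{prop-transp}
Let $u$ solve the heat equation on an open subset of $B_0(p,6)\times[0,T]$. Then
\begin{equation}\label{eq-Y}
D_Z\nabla u=\dv S+S(V),\qquad\mbox{so that}\qquad|D_Z\nabla u|\leq\frac{C\varepsilon}{\sqrt t}.
\end{equation}
Moreover, if $w$ is a spatial vector field transported by $\Phi_t$, then
\begin{equation}\label{eq-w}
|D_Z(Pw)|\leq\frac Ct\left(\varepsilon+\frac{|\nabla u|}{\sqrt t}\right)|w|.
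\end{equation}
\end{prop}

\begin{proof}
We have $\partial_t\nabla u=\nabla\Delta u+2\Ric(\nabla u)$ and $\Delta\nabla u=\nabla\Delta u+\Ric(\nabla u)$. Hence $D_t\nabla u=\Delta\nabla u=\dv(P+S)$. The contracted Bianchi identity gives $\dv P=t\nabla\R$, which equals $-P(V)$ by the definition of $V$. Therefore
$$D_Z\nabla u=\dv(P+S)+(P+S)(V)=\dv S+S(V).$$

The field $w$ satisfies $[Z,w]=0$, that is, $D_Zw=\nabla_wV-\Ric(w)$. Commuting derivatives,
$$D_Z\big((P+S)w\big)=D_Z\nabla_w\nabla u=\nabla_w\big(\dv S+S(V)\big)+\mathbf{R}(Z,w)\nabla u.$$
We obtain
$$D_Z(Pw)=\nabla_w\big(\dv S+S(V)\big)+\mathbf{R}(Z,w)\nabla u-(D_ZS)w-S\big(\nabla_wV-\Ric(w)\big).$$
By (\ref{est-V}), (\ref{evo-S}) and lemma \ref{lem-std}, we have $|\mathbf{R}(Z,w)|\leq Ct^{-3/2}|w|$, and the three other terms are bounded by $C\varepsilon|w|/t$.
\end{proof}

\section{Summability of the soliton defect}\label{sec-sum}
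The main result of this section is the following.

\begin{theo}\label{theo-sum}
For each $b\geq1$ there are $T_0$ and $C$, depending only on $n$, $A$ and $b$, with the following property. If the flow is $A$-controlled at $p$ and $T\leq T_0$, then there is a smooth solution $u$ of the heat equation on $B_0(p,3)\times[0,T]$ such that $\nabla u(p,0)=0$ and
\begin{equation}\label{est-sum}
\int_0^T\left(t^{-n/2}\int_{B_0(p,b\sqrt t)}|S|\,d\mu_t\right)\frac{dt}{t}\leq C.
\end{equation}
\end{theo}

It is essential that $|S|$ appears here to the first power. We use the notation
$$r:=d_0(p,\cdot),\qquad\chi(s):=s^{-n}(1-s)_+^4\quad(s>0).$$

\subsection{A differential inequality}
The following lemma is a version, for the Euclidean norm, of an estimate in \cite[Section 3]{CLP}.

\begin{lemma}\label{lem-sub}
There is $C_0$ such that, for every solution $S$ of (\ref{evo-S}) and every $\delta>0$, the function $N_\delta:=\sqrt{|S|^2+\delta}$ satisfies
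$$(\partial_t-\Delta)N_\delta\leq(\R+C_0)N_\delta\qquad\mbox{on }B_0(p,10).$$
\end{lemma}

\begin{proof}
Diagonalize $S$ at a point, with eigenvalues $\lambda_i$. Then
$$\R|S|^2-2\langle\Rm\ast S,S\rangle=2\sum_{i<j}K_{ij}c_{ij},\qquad c_{ij}:=|S|^2-2\lambda_i\lambda_j.$$
Put $\kappa_{ij}:=K_{ij}+A/2$, so that $\kappa_{ij}+\kappa_{ik}\geq0$ for distinct $i,j,k$.

\begin{claim}\label{claim-alg}
$\sum_{i<j}\kappa_{ij}c_{ij}\geq0$.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-alg}]
For distinct $i,j,k$, let $c_{ij}^k:=(\lambda_i-\lambda_j)^2+\lambda_k^2$. Since $c_{ij}^k+c_{ik}^j-c_{jk}^i=(\lambda_j+\lambda_k-\lambda_i)^2$, we have
$$\kappa_{ij}c^k_{ij}+\kappa_{ik}c^j_{ik}+\kappa_{jk}c^i_{jk}=\frac12\sum_{\rm cyclic}(\lambda_j+\lambda_k-\lambda_i)^2(\kappa_{ij}+\kappa_{ik})\geq0.$$
On the other hand,
$$(n-2)c_{ij}=\sum_{k\neq i,j}c_{ij}^k+(n-3)\sum_{k\neq i,j}\lambda_k^2.$$
Multiply by $\kappa_{ij}$ and sum over $i<j$. The first term gives a sum of the nonnegative expressions above. The second one gives
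$$(n-3)\sum_k\lambda_k^2\sum_{i<j,\ i,j\neq k}\kappa_{ij}.$$
This vanishes if $n=3$. If $n\geq4$, the inner sum involves at least three indices. It is then a positive combination of terms $\kappa_{ij}+\kappa_{il}$, hence nonnegative.
\end{proof}

As $0\leq c_{ij}\leq2|S|^2$, the claim gives $2\langle\Rm\ast S,S\rangle\leq(\R+C_0)|S|^2$. We may assume $\R+C_0\geq0$. By (\ref{evo-S}),
$$(\partial_t-\Delta)|S|^2\leq-2|\nabla S|^2+2(\R+C_0)|S|^2,$$
and the lemma follows from $|\nabla|S|^2|\leq2|S||\nabla S|$.
\end{proof}

\subsection{The initial condition}
In this subsection, the metric is $g=g(0)$.

\begin{lemma}\label{lem-ini}
There is a smooth function $u_0$, compactly supported in $B_0(p,4)$ and equal to $r^2/2$ near $p$, such that $|u_0|\leq10$ and
$$\int\chi(r)\,|\nabla^2u_0-g|\,d\mu_0\leq C.$$
\end{lemma}

\begin{proof}
The function $r^2/2$ is locally semiconcave. Therefore $\Sigma:=\nabla^2(r^2/2)-g$ is a tensor valued Radon measure on $B_0(p,4)$. Its singular part is negative semidefinite. Its density is the classical expression, which is defined off the cut locus, and it is $O(r^2)$ near $p$.

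\begin{claim}\label{claim-tr}
As measures, $|\Sigma|\leq-3\tr\Sigma+Cr^2\,d\mu_0$.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-tr}]
This is clear for the singular part. Off the cut locus, $\Sigma(\nabla r)=0$. Let $\sigma_1\geq\dots\geq\sigma_{n-1}$ be the remaining eigenvalues, with eigenvectors $e_i$. Extend $e_i$ by parallel transport along the minimizing geodesic $\gamma$ from $p$. The second variation formula, applied to the field $(s/r)e_i$, gives
$$\sigma_i\leq-\frac1r\int_0^rs^2K(\gamma'(s),e_i)\,ds.$$
If $n=3$, this yields $\sigma_i\leq Ar^2/3$, and the claim follows.

If $n\geq4$, it yields $\sigma_1+\sigma_2\leq Ar^2/3$. Put $\tilde\sigma_i:=\sigma_i-Ar^2/6$, so that $\tilde\sigma_i\leq-\tilde\sigma_1$ for $i\geq2$. If $\tilde\sigma_1\leq0$, then $\sum|\tilde\sigma_i|=-\sum\tilde\sigma_i$. Otherwise $-\sum\tilde\sigma_i\geq(n-3)\tilde\sigma_1\geq\tilde\sigma_1$, and
$$\sum|\tilde\sigma_i|=-\sum\tilde\sigma_i+2\tilde\sigma_1\leq-3\sum\tilde\sigma_i.$$
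The claim follows in both cases.
\end{proof}

Let $a>0$. We integrate by parts and use $\chi'(s)\leq-n\chi(s)/s$:
$$-\int\chi(r+a)\tr\Sigma=\int\big(n\chi(r+a)+r\chi'(r+a)\big)\,d\mu_0\leq\int_{B_0(p,1)}\frac{na}{(r+a)^{n+1}}\,d\mu_0\leq C.$$
The last inequality follows from the Bishop-Gromov bound $\vol B_0(p,s)\leq Cs^n$ for $s\leq1$, which also gives $\int r^2\chi(r)\,d\mu_0\leq C$. By claim \ref{claim-tr} and monotone convergence as $a\to0$,
$$\int\chi(r)\,d|\Sigma|\leq C.$$

Finally, we mollify $r^2/2$ in charts, leaving it unchanged near $p$, where it is smooth. As for any function whose Hessian is a measure, the resulting functions $u_\eta$ converge uniformly to $r^2/2$ and satisfy
$$\limsup_{\eta\to0}\int\chi(r)|\nabla^2u_\eta-g|\,d\mu_0\leq\int\chi(r)\,d|\Sigma|.$$
It remains to take $\eta$ small and to cut off $u_\eta$ outside $B_0(p,3)$.
\end{proof}

\begin{rk}\label{rk-3d}
Claim \ref{claim-tr} is the only place where the sectional curvature is used in dimension three. Under a Ricci bound, the two eigenvalues $\sigma_1$ and $\sigma_2$ may cancel. This is a real phenomenon, since tangent cones of three-dimensional noncollapsed Ricci limit spaces need not be unique \cite{CN}. We do not know whether theorem \ref{theo-I} holds in that setting.
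\end{rk}

\subsection{Proof of theorem \ref{theo-sum}}
Choose a smooth domain $\Omega$ with $\overline{B_0(p,4)}\subset\Omega\subset B_0(p,5)$. Let $u$ solve the heat equation on $\Omega\times[0,T]$, with initial condition $u_0$ given by lemma \ref{lem-ini} and with zero boundary values. It is smooth up to $t=0$, and $\nabla u(p,0)=0$. The maximum principle gives $|u|\leq10$. By lemma \ref{lem-std}, we get the rough bound
\begin{equation}\label{est-rough}
|S|\leq\frac Ct\qquad\mbox{on }B_0(p,2)\times(0,T].
\end{equation}

Let $\rho$ be the regularization of $r$ provided by lemma \ref{lem-rho}, with its constant $C_1$. For $a\in(0,1)$ and $\Lambda\geq2C_1+3$, define on $B_0(p,2)\times(0,T]$
$$\sigma:=\rho+\Lambda\sqrt t+a,\qquad\psi:=\chi(\sigma).$$
Since $\sigma\geq r+3\sqrt t$, the function $\psi(\cdot,t)$ is of class $C^2$ and supported in $B_0(p,1)$.

\begin{claim}\label{claim-weight}
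For a suitable $\Lambda=\Lambda(n,A)$,
$$(\partial_t+\Delta+C_0)\psi\leq-\frac{|\chi'(\sigma)|}{\sqrt t}+Ct.$$
\end{claim}

\begin{proof}[Proof of claim \ref{claim-weight}]
We may assume $\sigma<1$. A direct computation gives
\begin{equation}\label{est-chi}
-\chi'(\sigma)\geq\sigma^{-n-1}(1-\sigma)^3\geq\chi(\sigma),\qquad|\chi''(\sigma)|\leq C\sigma^{-n-2}(1-\sigma)^2.
\end{equation}
By lemma \ref{lem-rho} and $t\leq1$,
$$(\partial_t+\Delta+C_0)\psi\leq-\left(\frac\Lambda2-C_1-C_0\right)\frac{|\chi'(\sigma)|}{\sqrt t}+C_1^2|\chi''(\sigma)|.$$
If $\sigma(1-\sigma)\geq\sqrt t$, then $|\chi''(\sigma)|\leq C|\chi'(\sigma)|/\sqrt t$, and this term is absorbed for $\Lambda$ large. Otherwise, $\sigma\geq3\sqrt t$ forces $\sigma\geq2/3$ and $1-\sigma\leq2\sqrt t$. In this case $|\chi''(\sigma)|\leq Ct$.
\end{proof}

Since $\partial_td\mu_t=-\R\,d\mu_t$, the scalar curvature term in lemma \ref{lem-sub} cancels. Integrating by parts, we find
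\begin{align*}
\frac{d}{dt}\int\psi N_\delta\,d\mu_t&\leq\int N_\delta\,(\partial_t+\Delta+C_0)\psi\,d\mu_t\\
&\leq-\int\frac{|\chi'(\sigma)|}{\sqrt t}N_\delta\,d\mu_t+Ct\int_{B_0(p,1)}N_\delta\,d\mu_t.
\end{align*}
The $g(t)$-volume of $B_0(p,1)$ is at most $C$, because $\R\geq-C$. By (\ref{est-rough}), the last term is therefore bounded by $C$ for $\delta\leq1$.

We integrate in time and let $\delta\to0$. As $t\to0$, the function $\psi$ converges uniformly to $\chi(r+a)\leq\chi(r)$, and $S$ converges to $\nabla^2u_0-g(0)$. Lemma \ref{lem-ini} then gives
$$\int_0^T\int\frac{|\chi'(\sigma)|}{\sqrt t}\,|S|\,d\mu_t\,dt\leq C.$$
The constant does not depend on $a$, so by Fatou's lemma the same bound holds with $a=0$.

On $B_0(p,b\sqrt t)$ we then have $\sigma\leq(b+C_1+\Lambda)\sqrt t$, which is at most $1/2$ if $T_0$ is small. By (\ref{est-chi}), $|\chi'(\sigma)|/\sqrt t\geq c(n,A,b)\,t^{-n/2-1}$ on this ball. This proves (\ref{est-sum}).\qed

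\subsection{Proof of theorem \ref{theo-dist}}\label{sec-end}
Let $x(t):=\Phi_t(p)$, and suppose that this curve stays in $B_0(p,1)$ up to time $s$. The metrics $g(t)$, $t\in[s/2,s]$, are uniformly equivalent there. By (\ref{est-V}), the arc $x([s/2,s])$ has $g(s)$-length at most $C\sqrt s$. Lemma \ref{lem-std} gives $d_0(x(s/2),x(s))\leq C\sqrt s$. Summing over dyadic intervals,
$$d_0(p,x(s))\leq C\sqrt s.$$
If $T_0$ is small, the curve therefore never leaves $B_0(p,1)$, and it is defined on $[0,T]$.

By lemma \ref{lem-std} again, there is $b=b(n,A)$ such that
$$B_t(x(t),\sqrt t)\subset B_0(p,b\sqrt s)\qquad\forall s\in[t/2,t].$$
Let $u$ be given by theorem \ref{theo-sum} for this value of $b$. Denote by $e(t)$ the quantity between parentheses in (\ref{est-sum}), and write $\varepsilon(t):=\varepsilon(x(t),t)$. The interior estimates of lemma \ref{lem-std}, applied to $S$, give
$$\varepsilon(t)\leq C\int_{t/2}^te(s)\frac{ds}{s}.$$
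By Fubini's theorem and (\ref{est-sum}),
\begin{equation}\label{est-eps}
\int_0^T\varepsilon(t)\frac{dt}t\leq C.
\end{equation}

Next, let $y(t):=|\nabla u|(x(t),t)$. Since $y(0)=0$, estimate (\ref{eq-Y}) gives $y(t)\leq C\int_0^t\varepsilon(s)s^{-1/2}ds$. Hence
\begin{equation}\label{est-y}
\int_0^T\frac{y(t)}{\sqrt t}\frac{dt}t\leq C\int_0^T\frac{\varepsilon(s)}{\sqrt s}\left(\int_s^\infty t^{-3/2}dt\right)ds=2C\int_0^T\varepsilon(s)\frac{ds}s\leq C.
\end{equation}

Finally, let $w\in T_pM$ be nonzero and let $w(t):=d_p\Phi_t(w)$. The connection $D$ is metric and $|w(t)|\leq2|Pw(t)|$. So (\ref{eq-w}) implies
$$\left|\frac d{dt}\log|Pw(t)|\right|\leq\frac Ct\left(\varepsilon(t)+\frac{y(t)}{\sqrt t}\right).$$
By (\ref{est-eps}) and (\ref{est-y}), the integral of the right-hand side over $[0,T]$ is at most $C$. We conclude by using $P(0)=g(0)$ and $g/2\leq P\leq Cg$.\qed

\section{Bi-Lipschitz structure of limit spaces}\label{sec-app}

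\subsection{Complete flows}
Suppose that $M$ is connected, that the flow is complete and $A$-controlled at every point, and that $T\leq T_0$. By theorem \ref{theo-dist}, $\Phi_T$ is defined on all of $M$ and
\begin{equation}\label{est-glob}
C^{-2}g(0)\leq\Phi_T^*g(T)\leq C^2g(0).
\end{equation}
In particular $\Phi_T^*g(T)$ is complete, so $\Phi_T$ is a covering map. It is injective by uniqueness of integral curves. Hence it is a diffeomorphism.

\begin{proof}[Proof of theorem \ref{theo-I}]
Theorem \ref{theo-exi} with $s=\infty$ provides a complete flow. After increasing $A$, it is $A$-controlled at every point. Let $T:=\min\{\tau,T_0\}$, which depends only on $n$ and $v$, and set $\bar g:=\Phi_T^*g(T)$. The required bounds follow from (\ref{est-glob}), (\ref{hyp}) and Shi's estimates.
\end{proof}

The same argument applies to flows with a rough initial condition.

\begin{coro}\label{coro-rough}
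Let $(M^n,g(t))_{t\in(0,T]}$ be a complete connected Ricci flow satisfying (\ref{hyp}) everywhere. If $n=3$, assume also that its sectional curvature is at least $-A$. Suppose that $(M,d_t,p)$ converges to $(X,d,o)$ in the pointed Gromov-Hausdorff topology as $t\to0$. Then $(X,d)$ is $C(n,A)$-bi-Lipschitz homeomorphic to $(M,g(t))$ for every $t\leq\min\{T,T_0\}$.
\end{coro}

\begin{proof}
For $0<s<t$, the flow $g(s+\cdot)$ is $A$-controlled at every point. This gives a $C$-bi-Lipschitz diffeomorphism from $(M,g(s))$ to $(M,g(t))$. It moves $p$ by at most $C$ for $g(s)$, hence also for $g(t)$, since $\Ric\geq-C$. Let $s\to0$ and apply lemma \ref{lem-lim}.
\end{proof}

\subsection{Charts}

\begin{prop}\label{prop-chart}
There is $L=L(n,v)$ with the following property. If $(M^n,g)$ is complete, $\Rm(g)+\Id\in\Cn$ and $\vol B(p,1)\geq v$, then there is an $L$-bi-Lipschitz embedding $F:B(p,1/L)\to\mathbb{R}^n$ with $F(p)=0$ whose image contains $B(0,1/L^2)$.
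\end{prop}

\begin{proof}
By the Bishop-Gromov theorem, the unit balls centered in $B(p,19)$ have volume at least $v'(n,v)>0$. Theorem \ref{theo-exi} with $s=20$ provides a flow which is $A$-controlled at every point of $B(p,2)$, for some $A=A(n,v)$. Let $T:=\min\{\tau,T_0\}$ and $q:=\Phi_T(p)$.

By (\ref{hyp}), there is $r_0(n,v)>0$ such that the normal coordinates of $g(T)$ on $B_T(q,r_0)$ distort tangent vectors by a factor at most $2$. Let $F$ be the composition of $\Phi_T$ with these coordinates. By theorem \ref{theo-dist}, $F$ is an injective local diffeomorphism on $B(p,r_1)$, where $r_1:=\min\{1,r_0/C\}$. It distorts tangent vectors by a factor at most $C':=2C$.

Minimizing geodesics between points of $B(p,r_1/2)$ stay in $B(p,r_1)$, so $F$ is $C'$-Lipschitz on $B(p,r_1/2)$. Lifting radial segments shows that $F(B(p,s))\supset B(0,s/C')$ for $s\leq r_1$. In particular $F^{-1}$ is defined and $C'$-Lipschitz on the convex set $B(0,r_1/C')$, which contains the image of $B(p,r_1/C'^2)$. It suffices to take $L:=C'^2/r_1$.
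\end{proof}

\subsection{Proof of theorem \ref{theo-II}}
\begin{enumerate}
\item Apply proposition \ref{prop-chart} to $(M_i,g_i,p_i)$. By lemma \ref{lem-lim}, a subsequence of the charts converges to an $L$-bi-Lipschitz embedding of $B(p,1/L)$ whose image contains $B(0,1/L^2)$. Any other point of $X$ is a limit of points of $M_i$ whose unit balls have volume uniformly bounded below, by the Bishop-Gromov theorem. The same argument applies there.

\item Let $\bar g_i$ be given by theorem \ref{theo-I}. By the Cheeger-Gromov compactness theorem, a subsequence of $(M_i,\bar g_i,p_i)$ converges smoothly to a complete manifold $(N,h,q)$ of bounded geometry. The identity maps from $(M_i,g_i)$ to $(M_i,\bar g_i)$ are $L$-bi-Lipschitz. By lemma \ref{lem-lim}, they subconverge to an $L$-bi-Lipschitz homeomorphism from $X$ to $N$.

\item Now $N$ is compact. Along the subsequence and for $i$ large, the smooth convergence provides diffeomorphisms $F_i:(M_i,g_i)\to(N,h)$ which are $2L$-bi-Lipschitz. By lemma \ref{lem-lim}, after a further extraction there is a $2L$-bi-Lipschitz homeomorphism $F:X\to N$ such that $\sup d_h(F_i,F\circ\theta_i)\to0$. The maps $H_i:=F^{-1}\circ F_i$ are $4L^2$-bi-Lipschitz, and $\sup d(H_i,\theta_i)\to0$. Every subsequence has a further subsequence with this property, so the statement holds for the whole sequence.\qed
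\end{enumerate}

\subsection{Proofs of theorem \ref{theo-III} and corollary \ref{coro-cones}}

\begin{proof}[Proof of theorem \ref{theo-III}]
For every $\lambda>0$, the metric $\lambda^{-2}g$ satisfies the assumptions of proposition \ref{prop-chart}. Scaling back, we get $L$-bi-Lipschitz embeddings of $B(p,\lambda/L)$ in $\mathbb{R}^n$ which send $p$ to $0$ and whose images contain $B(0,\lambda/L^2)$. As $\lambda\to\infty$, they subconverge to an $L$-bi-Lipschitz homeomorphism $F:M\to\mathbb{R}^n$. For the asymptotic cones, apply lemma \ref{lem-lim} to the maps $\lambda^{-1}F:(M,\lambda^{-2}g)\to\mathbb{R}^n$.
\end{proof}

\begin{proof}[Proof of corollary \ref{coro-cones}]
The expander of \cite{Der} has nonnegative curvature operator and is asymptotic to $C(X)$. By the Bishop-Gromov theorem, its balls of radius $r$ have volume at least $\vol(X)r^n/n$. The first statement follows from theorem \ref{theo-III}.

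If $n\geq4$, then $X$ has diameter at most $\pi$ and belongs to $\mathfrak{M}(n-1,v')$ for some $v'(n,v)>0$. Let $\bar g$ be given by theorem \ref{theo-I}. By the Cheeger-Gromov compactness theorem, there are finitely many of the manifolds $(X,\bar g)$ such that any other one is $2$-bi-Lipschitz diffeomorphic to one of them. Each of these finitely many models is diffeomorphic to the sphere by \cite{BW}, hence bi-Lipschitz diffeomorphic to the round sphere.
\end{proof}

\appendix
\section{Standard estimates}

The first two lemmata concern a flow which is $A$-controlled at $p$, with $T\leq T_0$.

\begin{lemma}\label{lem-std}
Let $x\in B_0(p,6)$ and $t\in(0,T]$.
\begin{enumerate}
\item There is $\beta=\beta(n)$ such that $B_t(x,b\sqrt t)\subset B_0(x,(b+\beta\sqrt A)\sqrt t)$, provided the last radius is at most $1$.
\item For all $k\geq0$, $|\nabla^k\Rm|(x,t)\leq C_k\,t^{-1-k/2}$.
\item Let $h$ be a function solving the heat equation, or a symmetric $2$-tensor solving (\ref{evo-S}), on $B_t(x,\sqrt t)\times[t/2,t]$. Then for all $k\geq0$,
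$$t^{k/2}|\nabla^kh|(x,t)\leq C_k\,t^{-n/2-1}\int_{t/2}^t\int_{B_t(x,\sqrt t)}|h|\,d\mu_s\,ds.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the shrinking balls lemma \cite[Corollary 3.3]{ST22}. The second consists of Shi's local estimates \cite{Shi}. For the third, rescale so that $t=1$. By (\ref{hyp}) and Shi's estimates, in normal coordinates on a ball of definite radius around $x$, the equation is a linear parabolic system with scalar principal part, whose coefficients are bounded together with all their derivatives. The inequality is the usual interior estimate for such systems.
\end{proof}

\begin{lemma}\label{lem-rho}
There are a constant $C_1$ and a smooth function $\rho$ on $B_0(p,2)\times(0,T]$ such that
$$|\rho-d_0(p,\cdot)|\leq C_1\sqrt t,\qquad|\nabla\rho|\leq C_1,\qquad|\partial_t\rho|+|\Delta\rho|\leq\frac{C_1}{\sqrt t}.$$
\end{lemma}

\begin{proof}
Let $r=d_0(p,\cdot)$ and $t_k:=4^{-k}T$. The metric $g(t_k)$ has bounded geometry at the scale $\sqrt{t_k}$. Hence there is a partition of unity $(\phi_j)_j$ on $B_0(p,2)$, subordinate to balls $B_{t_k}(z_j,\sqrt{t_k})$ with $z_j\in B_0(p,3)$, which has bounded overlap and satisfies $|\nabla^m\phi_j|\leq Ct_k^{-m/2}$ for $m\leq2$.

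By lemma \ref{lem-std}, the oscillation of $r$ on each of these balls is at most $C\sqrt{t_k}$. Thus $\rho_k:=\sum_jr(z_j)\phi_j$ satisfies
$$|\rho_k-r|\leq C\sqrt{t_k},\qquad|\nabla\rho_k|\leq C,\qquad|\nabla^2\rho_k|\leq\frac{C}{\sqrt{t_k}}.$$
These bounds remain valid for $g(t)$ with $t\in[t_k/4,4t_k]\cap(0,T]$. Indeed, these metrics are uniformly equivalent to $g(t_k)$, and their connections differ from that of $g(t_k)$ by at most $C/\sqrt{t_k}$.

Fix a smooth function $\vartheta$ with values in $[0,1]$, equal to $0$ near $1/4$ and to $1$ near $1$. It suffices to set $\rho:=\vartheta(t/t_k)\rho_k+(1-\vartheta(t/t_k))\rho_{k+1}$ for $t\in[t_{k+1},t_k]$.
\end{proof}

\begin{lemma}\label{lem-lim}
Let $(X_i,x_i)\to(X,x)$ and $(Y_i,y_i)\to(Y,y)$ be proper length spaces converging in the pointed Gromov-Hausdorff topology.
\begin{enumerate}
\item If $F_i:X_i\to Y_i$ are $L$-bi-Lipschitz homeomorphisms and $d(F_i(x_i),y_i)$ is bounded, then a subsequence converges to an $L$-bi-Lipschitz homeomorphism from $X$ to $Y$.
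\item Let $F_i:B(x_i,s_i)\to Y_i$ be $L$-bi-Lipschitz embeddings with $F_i(x_i)=y_i$, whose images contain $B(y_i,s_i/L)$, and assume $s_i\to s\in(0,\infty]$. Then a subsequence converges to an $L$-bi-Lipschitz embedding of $B(x,s)$ whose image contains $B(y,s/L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the Arzel\`a-Ascoli theorem to $F_i$ and to $F_i^{-1}$.
\end{proof}

\end{document}
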